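\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}
\newcommand{\bp}{\noindent{\em Proof: }}
\newcommand{\ep}{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Kato problem on planar open sets]{The Kato square root problem for real Neumann operators on arbitrary planar open sets}
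\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be any open subset of $\R^2$, and let $L=-\dv A\nabla$ be a uniformly elliptic operator on $\Omega$ with real, bounded, measurable, possibly non-symmetric coefficients and Neumann boundary conditions. We prove that the domain of $L^{1/2}$ is $H^1(\Omega)$ and that $\|L^{1/2}f\|_2\approx\|\nabla f\|_2$, with constants that depend only on the ellipticity of $A$. Previous results required $\Omega$ to be locally uniform.

The theorem is deduced from a square root estimate for degenerate operators whose weight need not be doubling or support a Poincar\'e inequality. The main tool is a bound on the crossing of two currents by a negative Sobolev norm of one of them. It comes from the fact that the level lines of a solution form a tree.
\end{abstract}

\maketitle

\noindent{\bf Keywords:} Kato square root problem, Neumann boundary conditions, rough domains, non-symmetric operators, degenerate weights.

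\tableofcontents

\section{Introduction and statement of the results}

\subsection{Introduction}

Let $\Omega\subset\R^n$ be open and let $A$ be a bounded, measurable, uniformly elliptic matrix on $\Omega$. The form
\[ \int_\Omega A\nabla u\cdot\overline{\nabla v}\,dx,\qquad u,v\in H^1(\Omega), \]
defines a maximal accretive operator $L$ on $L^2(\Omega)$, the Neumann realization of $-\dv A\nabla$. The square root problem, which goes back to Kato \cite{Ka61} and Lions \cite{Li62}, asks whether
\begin{equation}\label{K}\tag{K}
\Dom(L^{1/2})=H^1(\Omega)\qquad\text{and}\qquad \|L^{1/2}f\|_2\approx\|\nabla f\|_2 .
\end{equation}
For Hermitian $A$, this follows from the spectral theorem on every open set. Without symmetry there is no abstract argument \cite{Mc72}. The main known cases, all of which allow complex coefficients, are the following.
\begin{itemize}
\item \eqref{K} holds on $\R^2$ \cite{HM02} and on $\R^n$ \cite{AHLMT}. It has a degenerate version for weights in the class $A_2$ \cite{CR15}.
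\item It holds on Lipschitz domains \cite{AT03,AKM06}. Mixed boundary conditions are treated in \cite{AKM06,EHT14}, with a Lipschitz assumption near the Neumann part.
\item It holds on locally uniform sets \cite{BEH20}. Robin conditions in such geometries were added recently \cite{BR26}.
\end{itemize}
For Neumann conditions, the most general geometry is the one of Bechtel, Egert and Haller-Dintelmann.

\begin{theorem}[{\cite[Theorem 1.1]{BEH20}, Neumann case}]\label{ThBEH}
Let $\Omega\subset\R^n$ satisfy the $(\eps,\delta)$-condition of Jones, and assume that the diameters of its components are bounded below. Then $\Dom((1+L)^{1/2})=H^1(\Omega)$, with equivalent norms.
\end{theorem}

Such sets have a Sobolev extension operator, and therefore a Poincar\'e inequality at all small scales. A single outward cusp is enough to violate the hypothesis. On a general open set, which may have arbitrarily thin passages and a boundary of positive measure, none of these tools is available, and the authors of \cite{BEH20} describe the problem as wide open.\footnote{A solution on arbitrary domains was announced in the preprint arXiv:1902.01101. The later literature does not regard it as established: see \cite{BEH20}, and \cite{BHSTW}, where \cite{BEH20} is named as the state of the art.} To our knowledge, it was open in the plane even for the constant matrix $\left(\begin{smallmatrix}1&-1\\1&1\end{smallmatrix}\right)$, that is, for the Laplacian with an oblique derivative condition.

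In this article, we settle the Neumann problem for real coefficients in dimension two.

\subsection{Main results}

We write a real $2\times2$ matrix as $A=S+\kappa J$, where $S$ is symmetric, $\kappa\in\R$, and $J$ is the rotation by $\pi/2$.

\begin{theorem}\label{ThPlane}
Let $\Omega\subset\R^2$ be any open set, and let $A=S+\kappa J$ be real and measurable on $\Omega$, with $\Lambda^{-1}I\le S\le\Lambda I$ and $|\kappa|\le\Lambda$. Then \eqref{K} holds, with constants that depend only on $\Lambda$.
\end{theorem}

We treat the complement of $\Omega$ as a very poor conductor, and this leads to a statement about weights. Let $w:\Omega\to(0,1]$ be measurable, with $1/w\in L^\infty_{loc}(\Omega)$, and assume that
\begin{equation}\label{H}\tag{H}
\Lambda^{-1}wI\le S\le\Lambda wI\qquad\text{and}\qquad|\kappa|\le\Lambda w^2 .
\end{equation}
Let $H^1(\Omega,w)$ be the space of all $f\in H^1_{loc}(\Omega)$ with $f,\nabla f\in L^2(\Omega,w)$. The form above, with domain $H^1(\Omega,w)$, defines the operator $L=-w^{-1}\dv A\nabla$ on $L^2(\Omega,w)$.

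\begin{theorem}\label{ThMain}
Under \eqref{H}, we have $\Dom(L^{1/2})=H^1(\Omega,w)$ and
\[ \|L^{1/2}f\|_{L^2(\Omega,w)}\approx\|\nabla f\|_{L^2(\Omega,w)}, \]
with constants that depend only on $\Lambda$.
\end{theorem}

Theorem \ref{ThPlane} is the case $w=1$. Lower order terms can be added, and they may be complex.

\begin{corollary}\label{CorMain}
Let $\Omega$ and $A$ be as in Theorem \ref{ThPlane}. Let $b,b'\in L^\infty(\Omega;\mathbb C^2)$ and $c\in L^\infty(\Omega;\mathbb C)$ be such that the form
\[ \int_\Omega A\nabla u\cdot\overline{\nabla v}+(b\cdot\nabla u)\,\overline v+u\,b'\cdot\overline{\nabla v}+c\,u\,\overline v \]
is coercive on $H^1(\Omega)$. Then the square root of the associated operator has domain $H^1(\Omega)$.
\end{corollary}

\begin{remark}
We claim nothing for complex $A$, for mixed boundary conditions, or for $n\ge3$. Section \ref{S3} uses both the dimension and the fact that $A$ is real.
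\end{remark}

Let us describe the proof. Without a Poincar\'e inequality, the averages of $\nabla u$ say little about $u$, so we use the averages of the current $A\nabla u$. The difference between $L$ and $L^*$ is controlled by the crossing $\int|A\nabla u\wedge A\nabla v|$ of two currents, and we bound this crossing by the dyadic averages of one of the two, uniformly in $w$. We then show that these averages behave like a martingale with values in $\R^2$. A test function argument, run once for each of the two directions, gives the quadratic estimate.

Several ingredients come from elsewhere.
\begin{itemize}
\item The determinant inequality inside Lemma \ref{lemFlux} is a form of Serre's compensated integrability \cite{Se18}; see \cite{GRS} for planar versions. The way we apply it is modelled on the bound for the area of an amoeba \cite{PR04}. A related fact from homogenization is that the effective Hall coefficient of a planar composite obeys the same bounds as the local one \cite{BMM08}.
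\item Making the problem symmetric by coupling $A$ with $A^T$ is due to \cite{CG94,FP94}. The resulting subadditive quantities on cubes are those of \cite[Chapter 10]{AKM19}. The duality argument in Lemma \ref{lemMart} follows the Kolmogorov--Seliverstov--Plessner method.
\item Test functions adapted to $L$ are the strategy of \cite{HM02,AHLMT}, and our stopping regions are those of \cite{DS91}.
\end{itemize}

\subsection{Plan of the article and notation}

Section \ref{S2} describes the smooth setting in which the estimates are proved. Section \ref{S3} contains the crossing estimate and Section \ref{S4} the martingale. They are combined in Section \ref{S5} to give the quadratic estimate. In Section \ref{S6}, we pass to the limit and prove Theorem \ref{ThMain} and Corollary \ref{CorMain}.

The constants in $\lesssim$ and $\approx$ depend only on $\Lambda$. We write $a\wedge b=Ja\cdot b$, $\nabla^\perp=J\nabla$ and $\curl E=\partial_1E_2-\partial_2E_1$. Squares are open and parallel to the axes. The side length of $P$ is $\ell(P)$, the concentric dilate is $\lambda P$, and $P^\circ=\frac12P$.

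\section{The smooth setting}\label{S2}

\subsection{Currents and energy estimates}

In Sections \ref{S2} to \ref{S5}, we assume that $\Omega=\R^2$, that $w$ and $A$ are smooth and satisfy \eqref{H}, and that $0<\inf w\le\sup w\le1$. All functions are real. These assumptions are preserved by translations and dilations of the variable, and by $A\mapsto A^T$.

The norms of $L^2(U,w)$, $L^2(U)$ and $L^2(U,1/w)$ are denoted by $\|\cdot\|_{w,U}$, $\|\cdot\|_U$ and $\|\cdot\|_{1/w,U}$, and $U$ is dropped when it is clear. The {\bf currents} of a function $u$ are $F_u=A\nabla u$ and $F^*_u=A^T\nabla u$. Locally, $Lu=-w^{-1}\dv F_u$ and $L^*u=-w^{-1}\dv F_u^*$ are understood as distributions. We use without mention that
\[ \|F\|_w\le\|F\|\le\|F\|_{1/w},\qquad\|AE\|_{1/w}\approx\|E\|_w,\qquad\|\dv F_u\|_{1/w}=\|Lu\|_w . \]
Since $\det A\approx w^2$, every vector field $E$ satisfies
\begin{equation}\label{skew}
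|(F_u-F_u^*)\cdot E|=2|\kappa|\,|\nabla u\wedge E|\lesssim|F_u\wedge AE|\lesssim w|\nabla u||E| .
\end{equation}
We set
\begin{gather*}
\cD(U)=\{u\in H^1(U):Lu\in L^2(U)\},\\
\cD^*(U)=\{h\in H^1_{loc}(U):h,\,L^*h\in L^2(U)\}.
\end{gather*}
If $h\in\cD^*(U)$, $y\in H^1(U)$, and $U'\subset U$ satisfies $\dist(U',\partial U)\gtrsim t$, then
\begin{equation}\label{Cacc}
\|\nabla h\|_{w,U'}\lesssim\|\nabla y\|_{w,U}+t^{-1}\|h-y\|_{w,U}+t\|L^*h\|_{w,U}.
\end{equation}
This Caccioppoli inequality is obtained by testing $L^*h$ against $\rho^2(h-y)$, where $\rho$ is a cut-off function.

\subsection{Stopping regions}

Dyadic squares are obtained by repeated bisection of a given square, and sums over $P\subset T$ run over the dyadic subsquares of $T$, including $T$. The Haar projection $\D_PF$ equals $F_{P'}-F_P$ on each child $P'$ of $P$ and vanishes outside $P$, where $F_P$ is the Lebesgue average of $F$ on $P$. The {\bf mean current} of $u$ on $P$ is
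\[ \xi_P(u)=\frac1{|P|}\int_PF_u\,dx\in\R^2 . \]

\begin{definition}
A {\bf region} with top $T$ is a finite family $\cR$ of dyadic subsquares of $T$ that contains $T$, and contains $P'$ whenever $P\in\cR$ and $P\subset P'\subset T$. Its {\bf leaves} are the children of elements of $\cR$ that are not in $\cR$. They form a partition $\cL(\cR)$ of $T$, up to a null set.
\end{definition}

Fix $s=1/5$. For a dyadic square $R\subset T$, let
\[ \theta_\cR(R)=\max\Big\{\Big(\frac{\ell(R)}{\ell(P)}\Big)^{2s}:\ P\in\cR,\ \ell(R)\le\ell(P),\ R\subset3P\Big\}. \]
This function equals $1$ on $\cR$, and does not decrease when $R\ne T$ is replaced by its parent. Hence
\begin{equation}\label{levels}
\{R\subset T:\theta_\cR(R)>\tau\}\text{ is a region with top $T$, for every }\tau\in(0,1).
\end{equation}
Given numbers $e_R\ge0$, we put $e[\cR]=\sum_{R\subset T}\theta_\cR(R)e_R$. For a given $R$, at most nine squares $P$ of each size compete in the maximum. Summing a geometric series, we get
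\begin{equation}\label{add}
\sum_ie[\cR_i]\lesssim e[\cT]\qquad\text{if the $\cR_i$ are disjoint regions inside a region $\cT$.}
\end{equation}
For $u\in\cD(T)$, define two seminorms by
\begin{gather*}
\eps_\cR(u)^2=\ell(T)^2\|Lu\|_{w,T}^2+\sum_{R\subset T}\theta_\cR(R)\|\D_RF_u\|^2,\\
N_\cR(u)^2=|T|\,|\xi_T(u)|^2+\eps_\cR(u)^2 .
\end{gather*}
When $\cR=\{P\}$, we write $\eps_P$ and $N_P$. They control a negative Sobolev norm of the current. Indeed, $\|\D_R\phi\|^2\le|R|^{-1}\iint_{R\times R}|\phi(x)-\phi(x')|^2$, so that $\sum_{R\subset P}\ell(R)^{-2s}\|\D_R\phi\|^2\lesssim\|\phi\|_{H^s(\R^2)}^2$. Therefore
\begin{equation}\label{Haar}
\Big|\int_P\phi\,\big(F_u-\xi_P(u)\big)\Big|\lesssim\eps_P(u)\|\phi\|_{H^s(\R^2)}\qquad\text{if }\ell(P)=1 .
\end{equation}

\section{The crossing of two currents}\label{S3}

\subsection{A bound by the total fluxes}

If $G$ is a bounded open set with piecewise smooth boundary and outer normal $\nu$, we write
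\[ \Phi_G(u)=\int_G|\dv F_u|+\int_{\partial G}|F_u\cdot\nu| . \]

\begin{lemma}\label{lemFlux}
For $u_1,u_2\in C^\infty(\overline G)$, we have $\int_G|F_{u_1}\wedge F_{u_2}|\lesssim\Phi_G(u_1)\Phi_G(u_2)$.
\end{lemma}

\bp
Let $U=(u_1,u_2)$ and $m_i=\Phi_G(u_i)$. Take $0\le\rho\in C_c^\infty(\R^2)$ with integral $1$, and define a smooth, compactly supported matrix field by
\[ M_{ij}(y)=\int_G\rho(y-U(x))\,F_{u_i}\cdot\nabla u_j\,dx . \]
The divergence of its $i$-th row is $d_i(y)=-\int_GF_{u_i}\cdot\nabla_x[\rho(y-U(x))]\,dx$. An integration by parts gives $\|d_i\|_{L^1}\le m_i$.

\medskip
\noindent{\bf (a) Upper bound on $\int\det M$.} Let $\phi_1$ and $a_1$ be the primitives of $M_{11}$ and $d_1$ in the variable $y_2$, starting from $-\infty$. Let $\phi_2$ and $a_2$ be the primitives of $M_{22}$ and $d_2$ in the variable $y_1$. As $M_{11}\ge0$,
\[ 0\le\phi_1(y)\le\int_\R M_{11}(y_1,\tau)\,d\tau=\int_{(-\infty,y_1)\times\R}d_1\le m_1 , \]
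and likewise $0\le\phi_2\le m_2$. Moreover $M_{12}=a_1-\partial_1\phi_1$ and $M_{21}=a_2-\partial_2\phi_2$. Thus
\[ \det M=\nabla\phi_1\cdot(M_{21},M_{22})-a_1a_2+a_1\partial_2\phi_2 . \]
The product $a_1\phi_2$ has compact support, so
\[ \int\det M=-\int\phi_1d_2-\int a_1a_2-\int\phi_2d_1\le3m_1m_2 . \]
For the middle term, we used that $|a_i(y)|$ is bounded by a function of $y_i$ alone whose integral is at most $m_i$.

\medskip
\noindent{\bf (b) Lower bound.} The determinant of a real $2\times2$ matrix is at least that of its symmetric part. The symmetric part of $(F_{u_i}\cdot\nabla u_j)_{ij}$ is $DU\,S\,DU^T$, and $\sqrt{\det}$ is superadditive on non-negative symmetric $2\times2$ matrices. With the area formula, we get
\[ \sqrt{\det M(y)}\ge\int_G\rho(y-U(x))\sqrt{\det S}\,|\det DU|\,dx=(\rho*n)(y), \]
where $n(y)=\sum_{x\in G,\,U(x)=y}\sqrt{\det S(x)}$. Letting $\rho$ tend to the Dirac mass, we obtain
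\[ \int_G\det S\,|\det DU|=\int\sum_{U(x)=y}\det S(x)\,dy\le\int n^2\le3m_1m_2 . \]
It remains to note that $|F_{u_1}\wedge F_{u_2}|=\det A\,|\det DU|$ and $\det A\lesssim\det S$.
\ep

\subsection{The tree of level arcs}

Lemma \ref{lemFlux} can be improved when the boundary flux of one current oscillates.

\begin{lemma}\label{lemTree}
Let $B$ be a disc, let $u,v\in C^\infty(\overline B)$, and let $m,\eta>0$. Assume that $Lu=0$, that $\Phi_B(u)\le m$, and that $|\int_IF_u\cdot\nu|\le\eta$ for every arc $I\subset\partial B$. Then
\[ \int_B|F_u\wedge F_v|\lesssim\eta\,\Phi_B(v)+(\eta m)^{1/2}\|\nabla v\|_{w,B}. \]
\end{lemma}

\bp
{\bf (a) Choice of the levels.} For almost every $c\in(0,\eta)$, all the numbers in $c+\eta\mathbb Z$ are regular values of $u$ and of $u|_{\partial B}$. The set $u^{-1}(c+\eta\mathbb Z)$ contains no closed curve, by the maximum principle. So it consists of finitely many disjoint smooth arcs $\alpha$ with both ends on $\partial B$. Write $I_u(\alpha)=\int_\alpha|F_u\cdot\nu|$, and define $I_v(\alpha)$ in the same way.

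On $\alpha$, we may take $\nu=\nabla u/|\nabla u|$, and then $F_u\cdot\nu\approx w|\nabla u|$ has a constant sign. By the divergence theorem, $I_u(\alpha)$ is the absolute value of the flux through an arc of $\partial B$. Hence
\[ I_u(\alpha)\le\eta\qquad\text{and}\qquad I_v(\alpha)^2\lesssim\eta\int_\alpha\frac{w|\nabla v|^2}{|\nabla u|}. \]
By the coarea formula, we can fix $c$ such that
\begin{equation}\label{coarea}
\sum_\alpha I_v(\alpha)^2\lesssim\|\nabla v\|_{w,B}^2 .
\end{equation}

\noindent{\bf (b) Cutting the tree.} The arcs divide $B$ into cells. Since each arc separates $B$, the cells and the arcs are the vertices and the edges of a finite tree. We give to a cell $G$ the mass $\int_{\partial G\cap\partial B}|F_u\cdot\nu|$. The total mass is at most $m$.

Choose a root. Among the vertices whose subtree has mass at least $\eta$, mark one that is farthest from the root, delete its subtree, and repeat as long as possible. This marks at most $m/\eta$ vertices. In the original tree, every component of the set of unmarked vertices has mass less than $\eta$. Let $\Sigma$ be the smallest subtree that contains the marked vertices, and mark in addition the vertices of degree at least $3$ in $\Sigma$. There are now at most $2m/\eta$ marked vertices.

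Call an arc a \emph{cut} if it borders a marked cell. The cuts divide $B$ into the marked cells and into \emph{blocks}, which correspond to the components of the set of unmarked vertices. A block has mass less than $\eta$. It borders at most two cuts, since otherwise it would contain a vertex of degree at least $3$ in $\Sigma$. Thus $\Phi_G(u)\le3\eta$ for every block $G$.

At most $4m/\eta$ cuts are edges of $\Sigma$. Any other cut $\alpha$ is the only cut of some block, and $I_u(\alpha)$ is at most the mass of that block. So the sum of $I_u(\alpha)$ over the cuts is at most $5m$, and
\begin{equation}\label{sumflux}
\sum_G\Phi_G(u)\le11m,
\end{equation}
where $G$ runs over the blocks and the marked cells.

\medskip
\noindent{\bf (c) Summation.} We apply Lemma \ref{lemFlux} on each block $G$. Write $\Phi_G(v)=p_G+q_G$, where $q_G$ is the contribution of the cuts. Then $\sum p_G\le\Phi_B(v)$, and $\sum q_G^2\lesssim\|\nabla v\|_{w,B}^2$ by \eqref{coarea}. Since $\sum\Phi_G(u)^2\le33\eta m$, the blocks contribute at most a constant times
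\[ \sum_G\Phi_G(u)(p_G+q_G)\lesssim\eta\,\Phi_B(v)+(\eta m)^{1/2}\|\nabla v\|_{w,B}. \]
On a marked cell $G$, the function $u$ stays within $\eta$ of a constant $c_G$, so
\[ \|\nabla u\|_{w,G}^2\lesssim\int_{\partial G}(u-c_G)F_u\cdot\nu\le\eta\,\Phi_G(u). \]
By \eqref{skew}, \eqref{sumflux} and the Cauchy--Schwarz inequality, the marked cells contribute at most a constant times $(\eta m)^{1/2}\|\nabla v\|_{w,B}$.
\ep

\subsection{A bound by the mean currents}

Let $\widetilde N_Q(u)^2$ be the sum of $N_{Q'}(u)^2$ over the nine squares $Q'$ of side $\ell(Q)$ that tile $3Q$.

\begin{proposition}\label{propCross}
If $u\in\cD(3Q)$ and $E$ is a smooth vector field on $\R^2$, then
\[ \int_Q|F_u\wedge AE|\lesssim\widetilde N_Q(u)\Big(\|E\|_{w,2Q}+\ell(Q)\|\dv AE\|_{2Q}+\ell(Q)\|\curl E\|_{2Q}\Big). \]
\end{proposition}

\bp
{\bf (a) Gradient fields.} We first show that, for $v\in C^\infty(2Q)$,
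\begin{equation}\label{cross}
\int_Q|F_u\wedge F_v|\lesssim\widetilde N_Q(u)\,V,\qquad V:=\|\nabla v\|_{w,2Q}+\ell(Q)\|\dv F_v\|_{2Q}.
\end{equation}
By scaling, $Q$ is the unit square centered at $0$. We use polar coordinates $(r,\vartheta)$ and a function $\rho\in C_c^\infty(\frac12,\frac54)$ equal to $1$ on $[\frac34,1]$. Set
\begin{gather*}
b=\rho(r)\,r\,F_u\cdot\mathbf e_r,\qquad c=\rho(r)\,F_u\cdot\mathbf e_\vartheta,\\
h=\partial_rb+\partial_\vartheta c=\rho\,r\dv F_u+\rho'r\,F_u\cdot\mathbf e_r .
\end{gather*}
Let $\mathcal N$ be the sum of $\|\dv F_u\|_{B(0,1)}$ and of the norms of $b,c,h$ in $H^{-s}(\R\times\mathbb T)$. By \eqref{Haar}, $\mathcal N\lesssim\widetilde N_Q(u)$. We prove \eqref{cross} with $\mathcal N$ in place of $\widetilde N_Q(u)$. Both sides are then continuous for the topology of $H^2_{loc}(3Q)$, a space that contains $\cD(3Q)$, so we may assume that $u$ is smooth.

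Let $(\tau,n)\in\R\times\mathbb Z$ be the Fourier variables. If $|\tau|>|n|\ge1$, then $|\tau||\hat b|\le|n||\hat c|+|\hat h|$ gives $|n|^{-s}|\hat b|\le|\tau|^{-s}(|\hat c|+|\hat h|)$. If $|\tau|\le|n|$ and $n\ne0$, then $|n|\approx1+|\tau|+|n|$. It follows that
\[ \int_{3/4}^1\sum_{n\ne0}|n|^{-2s}\,\Big|\int_{\mathbb T}b(r,\vartheta)e^{-in\vartheta}d\vartheta\Big|^2dr\lesssim\mathcal N^2 . \]
We also have $\int_{3/4}^1\Phi_{B(0,r)}(v)\,dr\lesssim V$. Fix $r\in(\frac34,1)$ for which both integrands obey these bounds, and let $B=B(0,r)\supset Q$.

On $\partial B$, write $F_u\cdot\nu=\sum_{j\ge0}b_j$, where $b_0$ is constant and $b_j$ has frequencies $2^{j-1}\le|n|<2^j$ for $j\geq1$. Let $u_j\in C^\infty(\overline B)$ solve $F_{u_j}\cdot\nu=b_j$, with $Lu_0=Lu$, and with $Lu_j=0$ for $j\ge1$. Then $\nabla u=\sum\nabla u_j$ in $L^2(B)$. We have $\Phi_B(u_0)\le2\int_B|\dv F_u|\lesssim\mathcal N$, and we apply Lemma \ref{lemFlux} to $u_0$. For $j\ge1$, Lemma \ref{lemTree} applies to $u_j$ with $m\approx\|b_j\|_{L^2}$ and $\eta\approx2^{-j/2}\|b_j\|_{L^2}$. Since $s<1/4$, we conclude that
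\[ \int_B|F_u\wedge F_v|\lesssim\Big(\mathcal N+\sum_{j\ge1}2^{-j/4}\|b_j\|_{L^2}\Big)V\lesssim\mathcal NV . \]

\noindent{\bf (b) General fields.} For a dyadic square $R\subset Q$, let $p_R$ be the Newtonian potential with $\Delta p_R=1_{2R}\curl E$. Choose $\phi_R\in H^1_0(2R)$ such that $K_R=\nabla^\perp p_R-\nabla\phi_R$ satisfies $\dv AK_R=0$ in $2R$. Then
\[ \|K_R\|_{w,2R}\lesssim\|\nabla p_R\|_{2R}\lesssim\ell(R)\|\curl E\|_{2R}. \]
On $2R$, we can write $E-K_R=\nabla v_R$. As $\dv F_{v_R}=\dv AE$, the function $v_R$ is smooth. If $\hat R$ is the parent of $R$, then $L(v_R-v_{\hat R})=0$ on $2R\subset2\hat R$.

The sum of $1_R\nabla v_R$ over the squares of generation $j$ converges to $E$ in $L^2(Q)$. Hence
\[ \int_Q|F_u\wedge AE|\le\int_Q|F_u\wedge F_{v_Q}|+\sum_{R\subsetneq Q}\int_R|F_u\wedge F_{v_R-v_{\hat R}}| . \]
We apply \eqref{cross} to each term. The first one has the required bound. By definition, the sum of $\widetilde N_R(u)^2$ over generation $j$ is $\lesssim2^{2sj}\widetilde N_Q(u)^2$. So this generation contributes $\lesssim2^{(s-1)j}\widetilde N_Q(u)\,\ell(Q)\|\curl E\|_{2Q}$, which is summable in $j$.
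\ep

By duality, we can correct a solution for $L$ into a solution for $L^*$, at a cost that involves only mean currents.

\begin{proposition}\label{propAdj}
Let $\cR$ be a region with top $T$, let $U=\bigcup_{P\in\cR}P^\circ$, and let $u\in\cD(T)$. There are $y\in H^1(T)$, a divergence free field $g\in L^2(T)$, and $z,\zeta\in L^2(U)$ such that
\[ \|\nabla y\|_{w,T}^2+\|g\|_{1/w,T}^2+\sum_{P\in\cR}\ell(P)^{-2}\big(\|z\|_{w,P^\circ}^2+\|\zeta\|_{P^\circ}^2\big)\lesssim N_\cR(u)^2, \]
and such that $\tilde u=u-y-z$ belongs to $\cD^*(U)$ and satisfies
\[ F^*_{\tilde u}=F_u+g+\nabla^\perp\zeta,\qquad L^*\tilde u=Lu\qquad\text{in }U . \]
\end{proposition}

\bp
The function $d(x)=\min_{P\in\cR}(\ell(P)+\dist(x,P))$ is positive and $1$-Lipschitz, and $d\le\ell(P)$ on each $P\in\cR$. Let $\mathcal W$ be the family of those maximal dyadic squares $Q\subset T$ with $20\ell(Q)\le\inf_Qd$ that meet $U$. They cover $U$ up to a null set. On $3Q$ we have $18\ell(Q)\le d\le45\ell(Q)$, so the squares $3Q$ have bounded overlap. If $Q$ meets $P^\circ$, then $20\ell(Q)\le\ell(P)$, and thus $3Q\subset P\subset T$.

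We claim that
\begin{equation}\label{Whitney}
\sum_{Q\in\mathcal W}\widetilde N_Q(u)^2\lesssim N_\cR(u)^2 .
\end{equation}
Given $Q\in\mathcal W$, some $P_1\in\cR$ satisfies $\ell(P_1)+\dist(Q,P_1)\le45\ell(Q)$. Its ancestor $P\in\cR$ of side $\min(64\ell(Q),\ell(T))$ satisfies $3Q\subset3P$. So if $Q'$ is one of the nine squares that tile $3Q$, then $\theta_\cR(R)\gtrsim(\ell(R)/\ell(Q'))^{2s}$ for $R\subset Q'$. By bounded overlap, $\sum\eps_{Q'}(u)^2\lesssim\eps_\cR(u)^2$. By monotonicity, $\theta_\cR\gtrsim1$ on the set $\mathcal A$ of all the ancestors in $T$ of the squares $Q'$. The field $\xi_T(u)+\sum_{R\in\mathcal A}\D_RF_u$ has mean $\xi_{Q'}(u)$ on each $Q'$, and its norm in $L^2(T)$ is $\lesssim N_\cR(u)$. Hence $\sum|Q'||\xi_{Q'}(u)|^2\lesssim N_\cR(u)^2$, which proves \eqref{Whitney}.

From \eqref{skew}, Proposition \ref{propCross} and \eqref{Whitney}, every $E\in C_c^\infty(U;\R^2)$ satisfies
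\[ \Big|\int(F_u^*-F_u)\cdot E\Big|\lesssim N_\cR(u)\big(\|E\|_w+\|d\dv AE\|_{1/w}+\|d\curl E\|\big). \]
The Hahn--Banach theorem gives $G,z,\zeta$ on $U$ with $\|G\|_{1/w}+\|z/d\|_w+\|\zeta/d\|\lesssim N_\cR(u)$ and, as distributions,
\[ F_u^*-F_u=G+A^T\nabla z+\nabla^\perp\zeta\qquad\text{in }U . \]
Extend $G$ by zero. By the Lax--Milgram lemma, $G=A^T\nabla y+g$ with $y\in H^1_0(T)$, $\dv g=0$ and $\|\nabla y\|_w+\|g\|_{1/w}\lesssim\|G\|_{1/w}$. This gives the formula for $F^*_{\tilde u}$, and its divergence is the identity $L^*\tilde u=Lu$. The coefficients being smooth, $\tilde u\in H^2_{loc}(U)$. Finally, $\sum_{P\in\cR}\ell(P)^{-2}1_P\lesssim d^{-2}$.
\ep

\section{A martingale of approximate solutions}\label{S4}

\subsection{Admissible families}

\begin{definition}
A family $(u_P)_{P\subset T_0}$, with $u_P\in\cD(P)$, is {\bf admissible} with weights $e_P\ge0$ if every region $\cR$ with dyadic top $T\subset T_0$ satisfies
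\[ \ell(T)^2\|Lu_T\|_{w,T}^2+\sum_{P\in\cR}\|\D_PF_{u_T}\|^2+\sum_{P\in\cL(\cR)}\|F_{u_P}-F_{u_T}\|_P^2\le\sum_{P\in\cR}e_P . \]
\end{definition}

We apply this to the regions \eqref{levels} and integrate in $\tau$ to get
\begin{equation}\label{adm1}
\eps_\cR(u_T)^2\le e[\cR].
\end{equation}
By orthogonality of the Haar projections, we also have
\begin{equation}\label{adm2}
\sum_{P\in\cL(\cR)}|P|\Big(|\xi_P(u_P)-\xi_T(u_T)|^2+|\xi_P(u_T)-\xi_T(u_T)|^2\Big)\lesssim\sum_{P\in\cR}e_P .
\end{equation}
The difference of two admissible families with weights $e$ and $e'$ is admissible with weights $2(e+e')$. If $u\in\cD(T)$, the {\bf constant family} $u_P=u|_P$ is admissible with weights $e_P=\ell(P)^2\|Lu\|_{w,P}^2+\|\D_PF_u\|^2$, and these satisfy
\begin{equation}\label{const}
e[\cR]\lesssim\eps_\cR(u)^2\qquad\text{for every region $\cR$ with top $T$.}
\end{equation}

\begin{lemma}\label{lemMart}
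Let $T$ be a square, let $y\in H^1(T)$, and let $g\in L^2(T)$ be divergence free. There is an admissible family $(y_P)_{P\subset T}$ with weights $e_P$, and there are $y_P^*\in H^1(P)$ and $\chi_P\in H^1_0(P)$, such that
\[ L^*y_P^*=Ly_P,\qquad F_{y_P}-F^*_{y_P^*}=g-\nabla^\perp\chi_P\qquad\text{in }P, \]
and
\[ \|F_{y_T}\|^2+\sum_{P\subset T}\Big(e_P+\frac{\|y-y_P-y_P^*\|_{w,P}^2+\|\chi_P\|_P^2}{\ell(P)^2}\Big)\lesssim\|\nabla y\|_w^2+\|g\|_{1/w}^2 . \]
\end{lemma}

\bp
{\bf (a) A nest of projections.} Let $\ell_k=2^{-k}\ell(T)$, and let $H_k$ be the direct sum of the spaces $H^1_0(P)$ over the squares of generation $k$. Let $\mathbf H$ be the Hilbert space of triples $X=(E,E^*,(z_j)_{j\ge0})$, made of two vector fields and a sequence of functions on $T$, with
\[ \|X\|^2=\int_TSE\cdot E+SE^*\cdot E^*+w\sum_jz_j^2 . \]
For a function $\phi$ and a field $h$, let
\[ [\phi,h]=\big(\tfrac12S^{-1}(A^T\nabla\phi+h),\ \tfrac12S^{-1}(A\nabla\phi-h)\big). \]
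This is the unique pair $(E,E^*)$ with $E+E^*=\nabla\phi$ and $AE-A^TE^*=h$. Define
\[ \mathbf V_k=\Big\{([\phi,\nabla^\perp\chi],(z_j)):\ \phi,\chi\in H_k,\ \ z_j=0\text{ for }j<k,\ \ \sum_j\ell_jz_j=\phi\Big\}. \]
These subspaces of $\mathbf H$ are closed and decreasing. Let $\Pi_k$ be the orthogonal projection onto $\mathbf V_k^\perp$. If $P$ has generation $k$, then $\mathbf V_k$ is invariant under multiplication by $1_P$, so $\Pi_k$ commutes with $1_P$. The operators $\Delta_P=1_P(\Pi_{k+1}-\Pi_k)$ are therefore mutually orthogonal projections.

\medskip
\noindent{\bf (b) The functions.} Let $Y=([y,g],0)$, so that $\|Y\|\lesssim\|\nabla y\|_w+\|g\|_{1/w}$. Write
\[ Y-\Pi_kY=([\phi_k,\nabla^\perp\chi_k],(z^k_j)),\qquad(E_k,E_k^*)=[y-\phi_k,\,g-\nabla^\perp\chi_k]. \]
We use that $\Pi_kY$ is orthogonal to $\mathbf V_k$. Varying $\chi$ shows that $E_k-E_k^*$ is curl free in each square $P$ of generation $k$. So is $E_k+E_k^*$. Hence $E_k=\nabla y_P$ and $E_k^*=\nabla y_P^*$ in $P$, and we can arrange that $y_P+y_P^*=y-\phi_k$. With $\chi_P=\chi_k|_P$, we have $F_{y_P}-F^*_{y_P^*}=g-\nabla^\perp\chi_P$, and thus $Ly_P=L^*y_P^*$.

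Next we vary $\phi$, with $z_j=\phi/\ell_j$ for a single index $j\ge k$. This gives $Ly_P=z^k_j/\ell_j$ in $P$ for every $j\ge k$, and so $\phi_k=\frac43\ell_k^2Ly_P$. The component $z_k$ of $\Delta_PY$ is $1_Pz^k_k$. Consequently
\begin{equation}\label{source}
\ell_k\|Ly_P\|_{w,P}=\tfrac34\ell_k^{-1}\|y-y_P-y_P^*\|_{w,P}\le\|\Delta_PY\| .
\end{equation}
The unweighted Poincar\'e inequality in $H_k$ gives $\|\chi_k\|\lesssim\ell_k\|Y\|$ and $\|\chi_k-\chi_{k+1}\|\lesssim\ell_k\|(\Pi_{k+1}-\Pi_k)Y\|$. By telescoping and Young's inequality, $\sum_k\ell_k^{-2}\|\chi_k\|^2\lesssim\|Y\|^2$. Clearly $\|F_{y_T}\|\lesssim\|Y\|$.

\medskip
\noindent{\bf (c) A square function.} Let $\cF X$ be one of the two components of $AE$. The map $\cF:\mathbf H\to L^2(T)$ has norm $\lesssim1$ and commutes with multiplication by bounded functions. Let $\E_k$ be the conditional expectation onto generation $k$. We claim that
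\begin{equation}\label{KSP}
\sum_k\|(\E_{k+1}-\E_k)\cF\Pi_kX\|^2\lesssim\|X\|^2\qquad\text{for }X\in\mathbf H .
\end{equation}
Let $b_k=\E_k\cF\Pi_k\cF^*1$. On a square $P$ of generation $k$, it equals $|P|^{-1}\|\Pi_k\cF^*1_P\|^2$. Thus $0\le b_k\lesssim1$, and $\Pi_k\le\Pi_{k+1}$ gives $b_k\le\E_kb_{k+1}$. The functions $c_k=b_{k+1}-\E_kb_{k+1}$ therefore satisfy $\E_kc_k^2\le\E_kb_{k+1}^2-b_k^2$. By telescoping, $\sum_{j\ge k}\int_Pc_j^2\lesssim|P|$ for every $P$ of generation $k$. The dyadic Carleson embedding theorem yields $\sum_k\|c_k\E_k\phi\|^2\lesssim\|\phi\|^2$.

Now let $\phi=\sum_k\phi^k$ be a finite sum with $\phi^k=(\E_{k+1}-\E_k)\phi$, and let $W=\sum_k\Pi_{k+1}\cF^*\phi^k$. Since the projections are nested,
\begin{align*}
\|W\|^2&\le2\sum_k\big\langle\Pi_{k+1}\cF^*\phi^k,\ \cF^*(\phi-\E_k\phi)\big\rangle\\
&=2\langle W,\cF^*\phi\rangle-2\sum_k\int\phi^k\,c_k\,\E_k\phi\ \lesssim\ \|W\|\|\phi\|+\|\phi\|^2 .
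\end{align*}
For the equality, we used that $\cF\Pi_{k+1}\cF^*$ commutes with multiplication by $\E_k\phi$, and that $\E_k\phi^k=0$. So $\|W\|\lesssim\|\phi\|$. By duality, \eqref{KSP} holds with $\Pi_{k+1}$ in place of $\Pi_k$. The claim follows, because $\sum_k\|(\Pi_{k+1}-\Pi_k)X\|^2\le\|X\|^2$.

\medskip
\noindent{\bf (d) Admissibility.} Let $e_P=C(\|\Delta_PY\|^2+\|\D_PF_{y_P}\|^2)$. By \eqref{KSP}, $\sum e_P\lesssim\|Y\|^2$. Given a region $\cR$ with top $T'$, let $X=\sum_{P\in\cR}\Delta_PY$. On a leaf $P$, the function $\cF X$ is the corresponding component of $F_{y_P}-F_{y_{T'}}$. On a square $P\in\cR$ of generation $k$, the same is true of $\cF\Pi_kX$. By \eqref{KSP} again,
\[ \sum_{P\in\cL(\cR)}\|F_{y_P}-F_{y_{T'}}\|_P^2+\sum_{P\in\cR}\|\D_P(F_{y_P}-F_{y_{T'}})\|^2\lesssim\sum_{P\in\cR}\|\Delta_PY\|^2 . \]
Together with \eqref{source}, this shows that $(y_P)$ is admissible if $C=C(\Lambda)$ is large.
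\ep

\subsection{A stopping time decomposition}

For a $2\times n$ matrix $M$, with $n\in\{1,2\}$, let $|M|$ be its Hilbert--Schmidt norm and let $\sigma(M)=\min_{|c|=1}|Mc|$. The function $\sigma$ is $1$-Lipschitz. If $M$ has columns $a$ and $q$, we write $\sigma(a,q)$, and we have
\begin{equation}\label{sing}
|a\wedge q|\le(|a|+|q|)\,\sigma(a,q).
\end{equation}

\begin{lemma}\label{lemStop}
Let $\cT$ be a region with top $T_0$, and let $(u^i_P)_{P\subset T_0}$, $1\le i\le n$, be admissible with weights $e_P$. Let $M_P$ be the matrix with columns $\xi_P(u^i_P)$, and let $\sigma_P=\sigma(M_P)$. Then $\cT$ is a disjoint union of regions $\cR$, with tops $T=T_\cR$, such that
\begin{equation}\label{stop}
|M_P-M_T|+\sum_i|\xi_P(u^i_T)-\xi_T(u_T^i)|\le\frac{\sigma_T}4\qquad\text{for }P\in\cR,
\end{equation}
and
\begin{equation}\label{pack}
\sum_\cR\big(|T|\sigma_T^2+e[\cR]\big)\lesssim|T_0||M_{T_0}|^2+e[\cT].
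\end{equation}
\end{lemma}

\bp
Start from $T=T_0$, and let $\cR$ be the largest region with top $T$ inside $\cT$ on which \eqref{stop} holds. The leaves of $\cR$ that belong to $\cT$ are the next tops, and we iterate.

If a leaf $P$ of $\cR$ violates \eqref{stop}, then $\sigma_T$ is at most four times the left-hand side of \eqref{stop}. By \eqref{adm2}, the sum of $|P|\sigma_T^2$ over these leaves is $\lesssim\sum_{P\in\cR}e_P$. Any other leaf $P$ of $\cR$ is a leaf of $\cT$, and $\sigma_T\le2\sigma_P\le2|M_P|$. Each leaf of $\cT$ is a leaf of exactly one $\cR$, and \eqref{adm2} applied to $\cT$ gives
\[ \sum_{P\in\cL(\cT)}|P||M_P|^2\lesssim|T_0||M_{T_0}|^2+\sum_{P\in\cT}e_P . \]
This bounds $\sum|T|\sigma_T^2$, and $\sum e[\cR]$ is bounded by \eqref{add}.
\ep

\section{Consequences of the crossing estimate}\label{S5}

\subsection{Estimates on a single square}

Let $P$ be a square of side $\ell$. We measure the distance from $f$ to the solutions for $L^*$ by the seminorm
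\[ \beta_P(f)=\inf_{h\in\cD^*(P^\circ)}\Big(\ell^{-1}\|f-h\|_{w,P^\circ}+\ell\|L^*h\|_{w,P^\circ}\Big). \]
Let $\langle F\rangle_P=\int\varphi_PF$, where $\varphi_P\in C_c^\infty(\frac14P)$ has integral $1$ and is obtained by rescaling a fixed function. By the Cauchy--Schwarz inequality and \eqref{Haar},
\begin{equation}\label{avg}
\begin{gathered}
\ell|\langle F\rangle_P|\lesssim\|F\|_{\frac14P},\qquad\ell|\langle\nabla^\perp\zeta\rangle_P|\lesssim\ell^{-1}\|\zeta\|_{P^\circ},\\
\ell|\langle F_u\rangle_P-\xi_P(u)|\lesssim\eps_P(u).
\end{gathered}
\end{equation}
For $u\in\cD(P)$ and $q\in\R^2$, define
\begin{multline*}
\delta_P(u,q)=\eps_P(u)+\inf_{h\in\cD^*(P^\circ)}\Big(\ell^{-1}\|u-h\|_{w,P^\circ}+\ell\|L^*h\|_{w,P^\circ}\\
+\ell\,|\langle F_u+F_h^*\rangle_P-2q|\Big).
\end{multline*}
This is a seminorm in $(u,q)$, and $\beta_P(u)\le\delta_P(u,q)$. It is small when $u$ is a good test function for the direction $q$. Finally, we set
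\[ \gamma_P(q)=\inf_{u\in\cD(P)}\delta_P(u,q),\qquad\Gamma_P=\max_{|q|=1}\gamma_P(q). \]
The function $\gamma_P$ is a seminorm on $\R^2$, and $\Gamma_P\le2\ell$.

\begin{lemma}\label{lemLocal}
There is $C_0=C_0(\Lambda)$ such that the following holds for $u,u'\in\cD(P)$ and $q\in\R^2$.
\begin{enumerate}[(i)]
\item $\beta_P(u)\lesssim\ell|\xi_P(u)|+\eps_P(u)$.
\item $\ell|q|\le C_0\big(\ell|\xi_P(u)|+\delta_P(u,q)\big)$.
\item $\beta_P(u)\lesssim\Gamma_P|\xi_P(u)|+\eps_P(u)$.
\item If $|\xi_P(u)|\le2|q|$, then
\[ \beta_P(u)\lesssim\eps_P(u)+\delta_P(u',q)+\Gamma_P\,\sigma(\xi_P(u),q)+\Gamma_P\,\sigma(\xi_P(u'),q). \]
\end{enumerate}
\end{lemma}

\bp
Let $y,g,z,\zeta,\tilde u$ be given by Proposition \ref{propAdj} for $u$ and $\cR=\{P\}$.

(i) We have $\beta_P(\tilde u)\le\ell\|Lu\|_w$ and $\beta_P(z)\le\ell^{-1}\|z\|_w$. Let $h$ solve the Neumann problem $h+\ell^2L^*h=y$ in $P$. Testing with $h-y$ gives $\|h-y\|_w\lesssim\ell\|\nabla y\|_w$, so $\beta_P(y)\lesssim\|\nabla y\|_w$. Hence $\beta_P(u)\lesssim N_P(u)$.

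(ii) Let $h\in\cD^*(P^\circ)$. Since $(h-\tilde u)-y=(h-u)+z$, inequality \eqref{Cacc} gives
\[ \|\nabla(h-\tilde u)\|_{w,\frac14P}\lesssim N_P(u)+\ell^{-1}\|u-h\|_{w,P^\circ}+\ell\|L^*h\|_{w,P^\circ}. \]
Now $F_u+F_h^*=2F_u+g+\nabla^\perp\zeta+F^*_{h-\tilde u}$. By \eqref{avg}, $\ell|\langle F_u+F_h^*\rangle_P|$ obeys the same bound. We conclude by the triangle inequality and by taking the infimum over $h$.

(iii) If $\Gamma_P\ge\ell/(4C_0)$, we use (i). Otherwise take $\Gamma_P<\Gamma<\ell/(4C_0)$. Choose $v_1,v_2$ with $\delta_P(v_i,\mathbf e_i)<\Gamma$, where $(\mathbf e_1,\mathbf e_2)$ is the standard basis, and let $v_p=p_1v_1+p_2v_2$ for $p\in\R^2$. Then $\delta_P(v_p,p)\le2\Gamma|p|$, and (ii) gives $|p|\le2C_0|\xi_P(v_p)|$. So the linear map $p\mapsto\xi_P(v_p)$ is invertible. Take $p$ with $\xi_P(v_p)=\xi_P(u)$. By (i),
\[ \beta_P(u)\le\beta_P(v_p)+\beta_P(u-v_p)\lesssim\delta_P(v_p,p)+\eps_P(u)\lesssim\Gamma|\xi_P(u)|+\eps_P(u), \]
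and we let $\Gamma$ decrease to $\Gamma_P$.

(iv) If $\delta_P(u',q)\ge\ell|q|/(2C_0)$, we use (i). Otherwise $q\ne0$, and (ii) shows that $a'=\xi_P(u')$ satisfies $|a'|\gtrsim|q|$. Let $ca'$ be the orthogonal projection of $a=\xi_P(u)$ on $\R a'$. Then $|c|\lesssim1$. The identity $(a\wedge a')q+(a'\wedge q)a+(q\wedge a)a'=0$ and \eqref{sing} give
\[ |a-ca'|=\frac{|a\wedge a'|}{|a'|}\le\frac{|a\wedge q|}{|q|}+\frac{|a||a'\wedge q|}{|q||a'|}\lesssim\sigma(a,q)+\sigma(a',q). \]
It remains to apply (iii) to $u-cu'$, and to recall that $\beta_P(u')+\eps_P(u')\le\delta_P(u',q)$.
\ep

\subsection{Test functions}

\begin{lemma}\label{lemTest}
Let $\cR$ be a region with top $T$, and let $u\in\cD(T)$. There is an admissible family $(u'_P)_{P\subset T}$ with weights $e'_P$ such that
\[ |T||\xi_T(u'_T)|^2+e'[\cR]+\sum_{P\in\cR}\delta_P\big(u'_P,\xi_P(u)\big)^2\lesssim N_\cR(u)^2 . \]
In particular, $\sum_{P\in\cR}\gamma_P(\xi_P(u))^2\lesssim N_\cR(u)^2$.
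\end{lemma}

\bp
Take $y,g,z,\zeta,\tilde u$ from Proposition \ref{propAdj}, and apply Lemma \ref{lemMart} to $(y,g)$. The family $u'_P=u-y_P$ is admissible. By \eqref{const} and Lemma \ref{lemMart}, the first two terms have the required bound. By \eqref{add}, \eqref{adm1} and \eqref{const}, so does $\sum_{P\in\cR}(\eps_P(u'_P)^2+\eps_P(u)^2)$.

For $P\in\cR$, we use $h=\tilde u+y_P^*$ in the definition of $\delta_P$. On $P^\circ$,
\begin{gather*}
u'_P-h=z+(y-y_P-y_P^*),\qquad L^*h=Lu+Ly_P=2Lu-Lu'_P,\\
F_{u'_P}+F_h^*=2F_u+\nabla^\perp(\zeta+\chi_P).
\end{gather*}
With \eqref{avg}, we obtain
\begin{multline*}
\delta_P(u'_P,\xi_P(u))\lesssim\eps_P(u'_P)+\eps_P(u)\\
+\ell(P)^{-1}\big(\|z\|_{w,P^\circ}+\|\zeta\|_{P^\circ}+\|y-y_P-y_P^*\|_{w,P}+\|\chi_P\|_P\big).
\end{multline*}
The squares of the last four terms are summed by Proposition \ref{propAdj} and Lemma \ref{lemMart}.
\ep

Wherever two admissible families have independent mean currents, we have test functions for all directions.

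\begin{lemma}\label{lemTwo}
In the situation of Lemma \ref{lemStop} with $n=2$,
\[ \sum_{P\in\cT}\Gamma_P^2\sigma_P^2\lesssim|T_0||M_{T_0}|^2+e[\cT]. \]
\end{lemma}

\bp
Let $\cR$ be one of the regions of Lemma \ref{lemStop}, and let $T$ be its top. On $\cR$ we have $\sigma_P\le2\sigma_T$, so we may assume that $\sigma_T>0$. For $i=1,2$, let $v_i$ be the linear combination of $u^1_T$ and $u_T^2$ with coefficient vector $\sigma_TM_T^{-1}\mathbf e_i$. This vector has length at most $1$, and $\xi_T(v_i)=\sigma_T\mathbf e_i$. By \eqref{adm1} and \eqref{stop},
\[ N_\cR(v_i)^2\lesssim|T|\sigma_T^2+e[\cR],\qquad|\xi_P(v_i)-\sigma_T\mathbf e_i|\le\frac{\sigma_T}4\quad\text{for }P\in\cR . \]
Thus
\[ \sigma_T\Gamma_P\le\sum_i\gamma_P(\sigma_T\mathbf e_i)\le\sum_i\gamma_P(\xi_P(v_i))+\frac12\sigma_T\Gamma_P . \]
We absorb the last term. Lemma \ref{lemTest} then gives $\sum_{P\in\cR}\Gamma_P^2\sigma_P^2\lesssim|T|\sigma_T^2+e[\cR]$, and we sum over $\cR$ with \eqref{pack}.
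\ep

\begin{proposition}\label{propBeta}
For every square $T_0$ and every $f\in H^1(T_0)$,
\[ \sum_{P\subset T_0}\beta_P(f)^2\lesssim\|\nabla f\|_{w,T_0}^2 . \]
\end{proposition}

\bp
Apply Lemma \ref{lemMart} to $(y,g)=(f,0)$, and call the resulting functions $u_P$ and $u_P^*$. Since
\[ \beta_P(f-u_P)\le\ell(P)^{-1}\|f-u_P-u_P^*\|_{w,P}+\ell(P)\|Lu_P\|_{w,P}, \]
and since the last term is at most $e_P^{1/2}$, it is enough to bound $\sum_{P\in\cT}\beta_P(u_P)^2$ for an arbitrary region $\cT$ with top $T_0$.

Decompose $\cT$ by Lemma \ref{lemStop}, with $n=1$. Let $\cR$ be one of the regions, with top $T$. Here $\sigma_T=|\xi_T(u_T)|$. Set $K_\cR=|T|\sigma_T^2+e[\cR]$, so that $N_\cR(u_T)^2\le K_\cR$ by \eqref{adm1}. For $P\in\cR$, let $q_P=\xi_P(u_T)$. By \eqref{stop}, $|\xi_P(u_P)|\le\frac54\sigma_T\le2|q_P|$. Let $(u'_P)$ be the family given by Lemma \ref{lemTest} for $\cR$ and $u_T$. Lemma \ref{lemLocal}(iv) gives
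\[ \beta_P(u_P)\lesssim\eps_P(u_P)+\delta_P(u'_P,q_P)+\Gamma_P\sigma(\xi_P(u_P),q_P)+\Gamma_P\sigma(\xi_P(u'_P),q_P). \]
We square and sum over $P\in\cR$. The first term contributes $\lesssim e[\cR]$ by \eqref{add} and \eqref{adm1}, and the second $\lesssim K_\cR$ by Lemma \ref{lemTest}.

For the last two terms, consider the three admissible families $(u_P)_{P\subset T}$, $(u'_P)_{P\subset T}$ and $(u_T|_P)_{P\subset T}$. The sum $e''$ of their weights satisfies $e''[\cR]\lesssim K_\cR$, and their mean currents on $T$ are $\lesssim(K_\cR/|T|)^{1/2}$. We apply Lemma \ref{lemTwo} on the region $\cR$, first to the first and third families, and then to the second and third. Both terms contribute $\lesssim K_\cR$.

Finally, $\sum_\cR K_\cR\lesssim\|\nabla f\|_{w,T_0}^2$ by \eqref{pack} and Lemma \ref{lemMart}.
\ep

\subsection{The quadratic estimate}

\begin{proposition}\label{propQuad}
For $f\in H^1(\R^2)$,
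\begin{equation}\label{Q}\tag{Q}
\int_0^\infty\big\|f-(1+t^2L)^{-1}f\big\|_w^2\,\frac{dt}{t^3}\lesssim\|\nabla f\|_w^2 .
\end{equation}
\end{proposition}

\bp
As \eqref{H} is invariant under transposition, we may prove \eqref{Q} for $L^*$. Let $R_t=(1+t^2L^*)^{-1}$, and let $\mathcal Q_k$ be the standard grid of squares of side $2^{-k}$. We claim that
\begin{equation}\label{glue}
t^{-2}\|f-R_tf\|_w^2\lesssim\sum_{Q\in\mathcal Q_k}\beta_{3Q}(f)^2\qquad\text{for }2^{-k}\le t<2^{1-k}.
\end{equation}
Take any functions $h_Q\in\cD^*(\frac32Q)$ for which
\[ b^2:=\sum_{Q\in\mathcal Q_k}\Big(t^{-2}\|f-h_Q\|_{w,\frac32Q}^2+t^2\|L^*h_Q\|_{w,\frac32Q}^2\Big)<\infty . \]
Let $\rho_Q\in C_c^\infty(\frac54Q)$ be a partition of unity with $|\nabla\rho_Q|\lesssim1/t$, and let $h=\sum\rho_Qh_Q$. Then $\|f-h\|_w\lesssim tb$, and $h\in H^1(\R^2)$ by \eqref{Cacc} with $y=f$. Since $\sum\nabla\rho_Q=0$, we have $L^*h=H-w^{-1}\dv G$, where
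\[ G=\sum_Q(h_Q-f)A^T\nabla\rho_Q,\qquad H=\sum_Q\rho_QL^*h_Q-\frac1w\sum_Q\nabla\rho_Q\cdot A^T\nabla h_Q . \]
Clearly $\|G\|_{1/w}\lesssim b$. On a square $Q'\in\mathcal Q_k$, we can replace $h_Q$ by $h_Q-h_{Q'}$ in the last sum. We apply \eqref{Cacc} to this difference, with $y=0$, $U'=\frac54Q\cap Q'$ and $U=\frac32Q\cap\frac32Q'$. It follows that $t\|H\|_w\lesssim b$.

The function $v=h-R_th$ solves $v+t^2L^*v=t^2(H-w^{-1}\dv G)$. Testing with $v$ gives $\|v\|_w\lesssim t^2\|H\|_w+t\|G\|_{1/w}\lesssim tb$. As $R_t$ is a contraction, $\|f-R_tf\|_w\lesssim tb$, and \eqref{glue} follows.

Every integer has the form $2j$ or $2j+3$. So each square $3Q$ with $Q\in\mathcal Q_{k+1}$ is a dyadic child of a square $3Q'$ with $Q'\in\mathcal Q_k$. By Proposition \ref{propBeta}, for every $k_0\in\mathbb Z$,
\[ \sum_{k\ge k_0}\sum_{Q\in\mathcal Q_k}\beta_{3Q}(f)^2\le\sum_{Q\in\mathcal Q_{k_0}}\sum_{P\subset3Q}\beta_P(f)^2\lesssim\|\nabla f\|_w^2 . \]
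We let $k_0\to-\infty$ and use \eqref{glue}.
\ep

\section{Consequences for arbitrary open sets}\label{S6}

We use the following theorem of McIntosh \cite{Mc86}. If $L$ is a maximal accretive operator on a Hilbert space, then, with absolute constants,
\begin{equation}\label{McI}
\|L^{1/2}f\|^2\approx\int_0^\infty\|tL(1+t^2L)^{-1}f\|^2\,\frac{dt}t\qquad\text{for }f\in\Dom(L).
\end{equation}
The integral here is the one in \eqref{Q}.

\medskip
\noindent{\em Proof of Theorems \ref{ThPlane} and \ref{ThMain}.} We first extend \eqref{Q} to the setting of Theorem \ref{ThMain}. As the coefficients are real, it suffices to treat real $f$.

\medskip
\noindent{\bf (a) Measurable coefficients.} Assume that $\Omega=\R^2$ and $\inf w>0$. By mollifying $w$, $S/w$ and $\kappa/w^2$, we get smooth $w_j$ and $A_j$ that satisfy \eqref{H} with the same $\Lambda$, and that converge boundedly almost everywhere to $w$ and $A$. For fixed $t$, the functions $u_j=(1+t^2L_j)^{-1}f$ are bounded in $H^1(\R^2)$. Every weak limit solves $u+t^2Lu=f$, so $u_j$ converges weakly to $u=(1+t^2L)^{-1}f$. Then $w_j^{1/2}(f-u_j)$ converges weakly in $L^2$ to $w^{1/2}(f-u)$. By lower semicontinuity and Fatou's lemma, \eqref{Q} passes to the limit.

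\medskip
\noindent{\bf (b) Open sets.} Let $\Omega_j\Subset\Omega$ be open sets that increase to $\Omega$, and let $\rho_j\in C_c^\infty(\Omega)$ equal $1$ on $\Omega_j$. Since $1/w$ is locally bounded, there are $\lambda_j\in(0,1)$ such that
\begin{equation}\label{small}
\lambda_j\|\rho_j\phi\|_{H^1(\R^2)}^2\le\frac1j\|\phi\|_{H^1(\Omega,w)}^2\qquad\text{for all }\phi\in H^1(\Omega,w).
\end{equation}
Set $(w_j,A_j)=(w,A)$ on $\Omega_j$ and $(w_j,A_j)=(\lambda_j,\lambda_jI)$ elsewhere. These coefficients are covered by (a), with the same $\Lambda$.

Let $f\in H^1(\Omega,w)$, $f_j=\rho_jf$ and $u_j=(1+t^2L_j)^{-1}f_j$. By \eqref{small}, $\|\nabla f_j\|_{w_j}\to\|\nabla f\|_{w,\Omega}$, and the norms of $f_j$ and $u_j$ in $H^1(\R^2,w_j)$ are bounded. Along a subsequence, $1_{\Omega_j}u_j$ and $1_{\Omega_j}\nabla u_j$ converge weakly in $L^2(\Omega,w)$. The limits are $u$ and $\nabla u$ for some $u\in H^1(\Omega,w)$. Given $\phi\in H^1(\Omega,w)$, we test the equation of $u_j$ with $\rho_j\phi$. By \eqref{small} and the Cauchy--Schwarz inequality, the integral over $\R^2\setminus\Omega_j$ tends to $0$. In the limit,
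\[ \int_\Omega w(u-f)\phi+t^2\int_\Omega A\nabla u\cdot\nabla\phi=0 . \]
So $u=(1+t^2L)^{-1}f$, and the whole sequence converges. As in (a), \eqref{Q} passes to the limit.

\medskip
\noindent{\bf (c) Conclusion.} By \eqref{McI} and \eqref{Q}, $\|L^{1/2}f\|_w\lesssim\|\nabla f\|_w$ on $\Dom(L)$. This space is dense in $H^1(\Omega,w)$ and $L^{1/2}$ is closed, so $H^1(\Omega,w)\subset\Dom(L^{1/2})$ and the estimate extends to $H^1(\Omega,w)$. The same holds for $L^*$. For $f\in\Dom(L)$, we deduce that
\[ \|\nabla f\|_w^2\lesssim|\langle Lf,f\rangle_w|=|\langle L^{1/2}f,(L^*)^{1/2}f\rangle_w|\lesssim\|L^{1/2}f\|_w\|\nabla f\|_w . \]
Since $\Dom(L)$ is a core for $L^{1/2}$, the reverse inclusion and the reverse estimate follow.
\ep

\noindent{\em Proof of Corollary \ref{CorMain}.} We use two results of Lions \cite{Li62} about an operator $M$ given by a coercive form on $H^1(\Omega)$. First, $\Dom(M^{1/2})=[L^2(\Omega),\Dom(M)]_{1/2}$. Second, $\Dom(M^{1/2})=H^1(\Omega)$ if and only if $\Dom((M^*)^{1/2})=H^1(\Omega)$. Thus, among coercive forms, the property $\Dom(M^{1/2})=H^1(\Omega)$ is preserved by taking adjoints. It is also preserved by adding a bounded operator from $H^1(\Omega)$ to $L^2(\Omega)$, because this does not change $\Dom(M)$.

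By Theorem \ref{ThPlane}, $L^*+\mu$ has this property for $\mu>0$. We take $\mu$ large, add $\overline{b'}\cdot\nabla$, pass to the adjoint, and add $b\cdot\nabla+c-\mu$. The result is the operator of the corollary.
\ep

\end{document}
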